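\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^{d}}
\newcommand{\Sd}{\mathbb{S}^{d-1}}
\newcommand{\Ba}{\mathcal{B}}
\newcommand{\Dy}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\veps}{\varepsilon}
\newcommand{\wh}{\widehat}
\numberwithin{equation}{section}

\title[Local smoothing without multilinear estimates]{Local smoothing in adapted Besov spaces without multilinear estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
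A short, self-contained proof is given of the local smoothing estimates of Rozendaal and Schippa, for all dimensions and exponents. The underlying $\ell^{2}$-decoupling inequality is proved along the way, by an induction on the dimension that needs neither the multilinear Kakeya inequality nor a broad--narrow decomposition. We also recover their local well-posedness theorem for the cubic wave equation in the plane.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Setting}

For $d\geq2$ and $p\neq2$, the half-wave group $e^{it\sqrt{-\Delta}}$ is unbounded on $L^{p}(\Rd)$. Rozendaal and Schippa \cite{RS} introduced Besov spaces $\Ba^{s}_{p,2,2}(\Rd)$ on which it is bounded, and they proved sharp space-time $L^{p}$ estimates for initial data in these spaces. They used the estimates to solve the cubic wave equation
\begin{equation}\label{eq:NLW}
\begin{cases}
\partial_{t}^{2}u=\Delta_{x}u\pm|u|^{2}u,\quad (t,x)\in\R\times\R^{2},\\
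u(0)=f,\quad \dot{u}(0)=g,
\end{cases}
\end{equation}
with slowly decaying data. The aim of this article is to prove their estimates from first principles.

\subsection*{Decoupling and local smoothing}

The proof in \cite{RS}, like the related ones in \cite{Roz,HPRY}, identifies the norm of the initial data with the right-hand side of a decoupling inequality for the cone. It then quotes the theorem of Bourgain and Demeter \cite{BD}. Essentially all the difficulty lies in that theorem, so we do not assume it.

The Bourgain--Demeter argument, also in its streamlined forms \cite{BDguide,BCLP}, has three layers. The broad--narrow method of Bourgain and Guth \cite{BG} reduces decoupling to a multilinear inequality. The multilinear Kakeya inequality of Bennett, Carbery and Tao \cite{BCT} (see also \cite{Guth}) relates multilinear expressions at different scales. Finally, this relation is iterated along the scales $r,r^{2},r^{4},\ldots$.

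Simpler arguments exist in special cases. Li \cite{Li} gave a bilinear proof for the parabola, which Guo, Li, Yung and Zorin-Kranich \cite{GLYZ} extended to the moment curve. For the paraboloid in $\R^{3}$, Oliveira and Ramos \cite{OR} recently gave an elementary proof with the sharp logarithmic loss, a result also obtained by Lai and Xu (see the account in \cite{OR}). That proof expands an $L^{4}$ norm, and its key lemma fails in higher dimensions \cite[Remark 2.3]{OR}. Lossless estimates below the critical exponent have been announced in \cite{Lossless}. We have not had access to that proof and make no comparison with it.

\subsection*{Main results}

Set
\[
\overline{s}(p):=\max\Big(0,\frac{d-1}{4}-\frac{d+1}{2p}\Big).
\]
We give a new proof of the following theorem, which is \cite[Theorem 1.1]{RS}.

\begin{theorem}\label{thm:smoothing}
For all $d\geq2$, $2<p<\infty$, $\veps>0$ and $f\in\Ba^{\overline{s}(p)+\veps}_{p,2,2}(\Rd)$ one has
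\[
\|e^{it\sqrt{-\Delta}}f\|_{L^{p}([0,1]\times\Rd)}\lesssim_{d,p,\veps}\|f\|_{\Ba^{\overline{s}(p)+\veps}_{p,2,2}(\Rd)}.
\]
\end{theorem}

The proof uses Plancherel's theorem, H\"older's inequality, rescaling, kernel bounds and interpolation of Riesz--Thorin type. The first two layers above are replaced by a single linear estimate, Proposition \ref{prop:step}. In particular, no Kakeya or Loomis--Whitney inequality, wave packet decomposition or dyadic pigeonholing occurs. The norm equivalences from \cite{RS} are not needed either.

For completeness we also derive \cite[Theorem 1.2]{RS}. Here the classical Strichartz estimates are quoted, but only for the free evolution.

\begin{theorem}\label{thm:LWP}
Let $\veps>0$, and let $(p,r,s)$ be $(4,\frac{24}{7},\frac38)$ or $(6,4,\frac12)$. Set
\[
X:=\Ba^{\veps}_{p,2,2}(\R^{2})+\dot{H}^{s}(\R^{2}),\qquad Y:=\Ba^{\veps-1}_{p,2,2}(\R^{2})+\dot{H}^{s-1}(\R^{2}).
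\]
Then, for data in $X\times Y$, equation \eqref{eq:NLW} is analytically locally well posed in $S_{T}:=L^{r}([0,T],L^{p}(\R^{2}))\cap C([0,T],X)$, where $T$ depends only on $\|(f,g)\|_{X\times Y}$.
\end{theorem}

\subsection*{Techniques}

We describe the idea informally. For a $k$-dimensional paraboloid the critical exponent is $p=2+4/k$, and the dual exponent of $p/2$ is $q=1+k/2$. So lowering the dimension by one lowers $q$ by $1/2$.

Let $f$ be nearly extremal for decoupling, and concentrated on a set $U$. Suppose that, in the best direction, the $r$-neighbourhood of $U$ fills a fraction $r^{-h(r)}$ of each tube of width $r$ and length $r^{2}$ that it meets. At a cost of $r^{h(r)/q}$ we may fill up these tubes. Plancherel's theorem in the direction of the tubes then splits a cap of size $r^{-1}$ into slabs of thickness $r^{-2}$. On each slab, decoupling in one dimension less applies. The surplus $1/2$ in the exponent yields a gain of $(r^{2})^{-h(r^{2})/(2q)}$. Hence passing from caps of size $r^{-1}$ to caps of size $r^{-2}$ costs only
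\[
r^{(h(r)-h(r^{2}))/q}.
\]
A power loss in decoupling would thus force $h$ to drop by a fixed amount whenever $r$ is squared. This cannot continue, since $0\leq h\leq1$.

To our knowledge this mechanism is new, but several ingredients are borrowed. The iteration along repeated squares is from \cite{BD}. The use of lower-dimensional decoupling at its own critical exponent is inspired by \cite{GLYZ}, which is the closest earlier argument. Lemma \ref{lem:weighted} is a version of the passage from decoupling to refined decoupling in \cite{GIOW}, in a weighted form like those of \cite{CIW,CLPY}. The step from the paraboloid to the cone is the Pramanik--Seeger iteration \cite{PS}, as in \cite{BD}. All of these are proved below in the form that we need.

\subsection*{Organization}

Section \ref{sec:spaces} contains the definitions and some elementary facts about kernels and weights. Two weighted $L^{2}$ estimates are proved in Section \ref{sec:weighted}, and in Section \ref{sec:decoupling} we deduce decoupling from them. Theorems \ref{thm:smoothing} and \ref{thm:LWP} are proved in Sections \ref{sec:smoothing} and \ref{sec:LWP}.

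\subsection*{Notation}

Throughout, $n:=d-1$, $\hat{\xi}:=\xi/|\xi|$ and $|D|:=\sqrt{-\Delta}$, and $m(D)$ is the Fourier multiplier with symbol $m$. The scales $r$, $N$, $K$ and $R$ belong to $\{1,2,4,\ldots\}$. Implicit constants may depend on the dimension, on fixed exponents such as $\veps$ and $\delta$, and on the constants in the hypotheses. They do not depend on $r$, $N$ or $R$, nor on the cubes, planes and functions involved.

\section{Function spaces and weights}\label{sec:spaces}

This section recalls the adapted Besov spaces and sets up the decoupling problem.

\subsection{Definitions}

Let $\varphi,\psi\in C^{\infty}_{c}(\Rd)$ be radial and non-negative. Assume that $\varphi$ is supported in the unit ball and equals $1$ near zero, that $\psi$ is supported in $\{\frac12\leq|\xi|\leq2\}$, and that $\int_{0}^{\infty}\psi(\sigma\xi)^{2}\frac{d\sigma}{\sigma}=1$ for $\xi\neq0$. For $\omega\in\Sd$, set
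\[
\varphi_{\omega}(\xi):=\int_{0}^{4}\psi(\sigma\xi)c_{\sigma}\varphi\Big(\frac{\hat{\xi}-\omega}{\sqrt{\sigma}}\Big)\frac{d\sigma}{\sigma},\qquad c_{\sigma}:=\Big(\int_{\Sd}\varphi\Big(\frac{e_{1}-\omega'}{\sqrt{\sigma}}\Big)^{2}d\omega'\Big)^{-1/2}.
\]
Then $|\hat{\xi}-\omega|\leq2|\xi|^{-1/2}$ on $\supp\varphi_{\omega}$. Let $(\psi_{j})_{j\geq0}$ be a standard Littlewood--Paley partition of unity, with $\psi_{j}$ supported in $\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$ for $j\geq1$. Let $\rho\in C_{c}^{\infty}(\Rd)$ equal $1$ for $|\xi|\leq2$. With $f_{j,\omega}:=\psi_{j}(D)\varphi_{\omega}(D)f$, the space $\Ba^{s}_{p,2,2}(\Rd)$ from \cite{RS} consists of the tempered distributions $f$ for which
\[
\|f\|_{\Ba^{s}_{p,2,2}}:=\|\rho(D)f\|_{p}+\Big(\sum_{j=0}^{\infty}2^{2js}\int_{\Sd}\|f_{j,\omega}\|_{p}^{2}\,d\omega\Big)^{1/2}<\infty.
\]

One has $\int_{\Sd}\varphi_{\omega}(\xi)d\omega=\int_{0}^{4}\psi(\sigma\xi)b(\sigma)\frac{d\sigma}{\sigma}$, where $b(\sigma)\eqsim\sigma^{n/4}$. Hence the reciprocal of this function is a symbol of order $n/4$ on $\{|\xi|\geq\frac12\}$. Cutting it off to dyadic annuli gives multipliers $m_{j}$, $j\geq1$, such that
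\begin{equation}\label{eq:repro}
\psi_{j}(D)f=\int_{\Sd}m_{j}(D)f_{j,\omega}\,d\omega,\qquad\|\F^{-1}m_{j}\|_{1}\lesssim2^{jn/4}.
\end{equation}

We need two familiar kernel bounds, the second of which goes back to \cite{SSS}.

\begin{lemma}\label{lem:kernel}
\textup{(a)} For $\chi\in C^{\infty}_{c}(\Rd)$ and $t$ in a bounded set, $\|\F^{-1}((e^{it|\xi|}-1)\chi)\|_{1}\lesssim_{\chi}|t|$.

\textup{(b)} Let $C\geq1$, let $R$ be large and let $\omega\in\Sd$. Then there exists a smooth $\chi_{R,\omega}$, equal to $1$ near $\{R/2\leq|\xi|\leq2R,\ |\hat{\xi}-\omega|\leq CR^{-1/2}\}$ and supported in $\{R/4\leq|\xi|\leq4R,\ |\hat{\xi}-\omega|\leq2CR^{-1/2}\}$, such that
\[
\|\F^{-1}(e^{it|\xi|}\chi_{R,\omega})\|_{1}\lesssim(1+|t|)^{d+1}\qquad(t\in\R).
\]
\end{lemma}

\begin{proof}
In (a), a smooth piece of the symbol at $|\xi|\eqsim2^{-i}$ contributes $O(2^{-i}|t|)$, by dilation. In (b), take the product of bump functions of $|\xi|/R$ and of $R^{1/2}(\hat{\xi}-\omega)$, and suppose that $\omega=e_{d}$. In the coordinates $\xi=(R^{1/2}y',Ry_{d})$, the support is bounded and $y_{d}\eqsim1$ on it. There both $\chi_{R,\omega}$ and
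\[
|\xi|-\xi_{d}=\frac{|y'|^{2}}{(y_{d}^{2}+|y'|^{2}/R)^{1/2}+y_{d}}
\]
have uniformly bounded $y$-derivatives. The factor $e^{it\xi_{d}}$ only translates the kernel, so $d+1$ integrations by parts conclude the proof.
\end{proof}

\subsection{Caps and rescaling}

Let $\Dy_{r}$ be the collection of dyadic subcubes of $[0,1)^{n}$ of side length $1/r$. For $\tau\in\Dy_{r}$ and $C\geq1$, let $C\tau$ be the closed concentric dilate of $\tau$, and set
\[
P_{C}(\tau):=\{(\xi,\sigma)\in\R^{n}\times\R\mid\xi\in C\tau,\ |\sigma-|\xi|^{2}|\leq Cr^{-2}\}.
\]
For $0\leq k\leq n$, write
\[
p_{k}:=2+\frac{4}{k},\qquad q_{k}:=1+\frac{k}{2},\qquad\text{so that}\quad\frac{2}{p_{k}}+\frac{1}{q_{k}}=1.
\]

\begin{definition}\label{def:family}
A \emph{$k$-family} at scale $N$, with constant $C$, is a collection $(f_{\theta})_{\theta\in\Dy_{N}}$ in $L^{\infty}(\R^{n+1})$ with the following properties. Each $\wh{f_{\theta}}$ is supported in $P_{C}(\theta)$, and there is an affine $k$-plane $\Pi\subseteq\R^{n}$ such that $f_{\theta}=0$ unless $C\theta$ meets $\Pi$. We write $f:=\sum_{\theta}f_{\theta}$, and $f_{\tau}:=\sum_{\theta\subseteq\tau}f_{\theta}$ for larger dyadic cubes $\tau$.

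Let $\eta_{k}$ be the infimum of the $\eta\geq0$ such that, for every $C$, all such families satisfy
\[
\|f\|_{p_{k}}^{2}\lesssim_{C,\eta}N^{\eta}\sum_{\theta\in\Dy_{N}}\|f_{\theta}\|_{p_{k}}^{2}.
\]
\end{definition}

For $r\leq N$, the collection $(f_{\tau})_{\tau\in\Dy_{r}}$ is again a $k$-family, with the same $C$ and $\Pi$. By the Cauchy--Schwarz inequality, $\eta_{k}\leq n$. Moreover, $\eta_{0}=0$, since a $0$-family has $O(1)$ nonzero members. Decoupling for the paraboloid is the statement that $\eta_{n}=0$.

For $\tau=a+[0,1/r)^{n}\in\Dy_{r}$, set
\[
\Lambda_{\tau}(\xi,\sigma):=\Big(a+\frac{\xi}{r},|a|^{2}+\frac{2a\cdot\xi}{r}+\frac{\sigma}{r^{2}}\Big),\qquad L_{\tau}(x,t):=\Big(\frac{x+2ta}{r},\frac{t}{r^{2}}\Big).
\]
Thus $L_{\tau}$ is the transpose of the linear part of $\Lambda_{\tau}$. If $\theta\in\Dy_{N}$ is contained in $\tau$ and $\tilde{\theta}:=r(\theta-a)$, then $\Lambda_{\tau}P_{C}(\tilde{\theta})=P_{C}(\theta)$ and $L_{\theta}=L_{\tilde{\theta}}L_{\tau}$. A change of variables therefore shows that $k$-families at scale $N$ satisfy
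\begin{equation}\label{eq:rescale}
\|f_{\tau}\|_{p_{k}}^{2}\lesssim(N/r)^{\eta_{k}+\delta}\sum_{\theta\subseteq\tau}\|f_{\theta}\|_{p_{k}}^{2}
\end{equation}
for each $\delta>0$. We also note that
\begin{equation}\label{eq:norms}
r^{-2}|z|\lesssim|L_{\tau}z|\lesssim r^{-1}|z|\quad\text{and}\quad|L_{\theta}z|\lesssim(r/N)|L_{\tau}z|\qquad(z\in\R^{n+1}).
\end{equation}

\subsection{Flat weights}

Let $e$ denote either a dyadic cube or a radius $r$, and set $L_{r}z:=z/r$. For $m>n+1$, let $w_{e}^{(m)}$ be the probability density on $\R^{n+1}$ proportional to $(1+|L_{e}z|)^{-m}$. Fix $M:=2n+4$ and write $w_{e}:=w_{e}^{(M)}$. So $w_{r}$ averages over a ball of radius $r$, whereas $w_{\tau}$, for $\tau\in\Dy_{r}$, averages over a tube of width $r$ and length $r^{2}$.

Call $W\geq0$ \emph{$e$-flat of order $l$} if $W(z+y)\lesssim(1+|L_{e}y|)^{l}W(z)$ for all $y$ and $z$. For example, if $X\geq0$, then $X*w_{e}^{(m)}$ is $e$-flat of order $m$. Orders add under products, and they are multiplied by $|a|$ when taking $a$-th powers. By \eqref{eq:norms}, for $\tau\in\Dy_{r}$, an $r^{2}$-flat weight is $\tau$-flat and a $\tau$-flat weight is $r$-flat.

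We will use three rules, in which $X\geq0$ is arbitrary. Firstly, if $W$ is $e$-flat of order $l<m-n-1$, then directly from the definition
\begin{equation}\label{eq:pull}
(XW)*w_{e}^{(m)}\lesssim W\cdot(X*w_{e}^{(m-l)}),\quad\text{and in particular}\quad W*w_{e}^{(m)}\lesssim W.
\end{equation}
Secondly, if $W$ is $r$-flat of any fixed order, then $W\lesssim W*w_{r}$. Hence, for $\tau\in\Dy_{r}$,
\begin{equation}\label{eq:smear}
\int XW\lesssim\int(X*w_{r})W\quad\text{and}\quad(XW)*w_{\tau}\lesssim((X*w_{r})W)*w_{\tau}.
\end{equation}
Here the second inequality is the first one for the weight $Ww_{\tau}(z-\cdot)$. Thirdly,
\begin{equation}\label{eq:balls}
w_{r}*w_{r^{2}}\lesssim w_{r^{2}}.
\end{equation}
This is clear at points $|z|\leq r^{2}$. For other $z$, use that $w_{r}(y)\lesssim w_{r^{2}}(z)$ if $|y|\geq|z|/2$, and that $w_{r^{2}}(z-y)\lesssim w_{r^{2}}(z)$ otherwise.

Next, fix a smooth function which equals $1$ near $P_{C}([0,1)^{n})$ and is supported in $P_{2C}([0,1)^{n})$, and let $\wh{\Psi_{\theta}}$ be its composition with $\Lambda_{\theta}^{-1}$. Then $\Psi_{\theta}*f_{\theta}=f_{\theta}$ and $|\Psi_{\theta}|\lesssim w_{\theta}^{(2M)}$. By the Cauchy--Schwarz inequality,
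\begin{equation}\label{eq:const}
|\Psi_{\theta}*F|^{2}\lesssim|F|^{2}*w_{\theta}^{(2M)}\qquad(F\in L^{\infty}(\R^{n+1})).
\end{equation}

\begin{lemma}\label{lem:orth}
Let $W$ be $e$-flat of order $M$, and let $g_{1},g_{2},\ldots$ be finitely many bounded functions. Suppose that each point lies in at most $A$ of the sets $\supp\wh{g_{i}}+L_{e}^{T}B(0,1)$. Then $\int|\sum_{i}g_{i}|^{2}W\lesssim A\sum_{i}\int|g_{i}|^{2}W$.
\end{lemma}

\begin{proof}
Fix a nonzero Schwartz function $\Phi$ with $\supp\wh{\Phi}\subseteq B(0,1)$. By flatness,
\[
\int|g|^{2}W\eqsim|\det L_{e}|\int\|g\,\Phi(L_{e}(\cdot-y))\|_{2}^{2}\,W(y)\,dy
\]
for every $g$. Apply Plancherel's theorem for each $y$.
\end{proof}

\section{Weighted estimates}\label{sec:weighted}

Here we first rewrite decoupling as a weighted $L^{2}$ inequality. We then improve that inequality for weights with additional flatness.

\subsection{A weighted form of decoupling}

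The following lemma holds whatever the value of $\eta_{k}$.

\begin{lemma}\label{lem:weighted}
Let $0\leq k\leq n$ and $\delta>0$. Let $(f_{\theta})$ be a $k$-family at scale $N$, and let $\tau\in\Dy_{r}$ with $r\leq N$. Then, for all measurable $X\geq0$,
\[
\int|f_{\tau}|^{2}X^{1/q_{k}}\lesssim(N/r)^{\eta_{k}+\delta}\sum_{\theta\subseteq\tau}\int|f_{\theta}|^{2}(X*w_{\theta})^{1/q_{k}}.
\]
\end{lemma}

\begin{proof}
For $k=0$ there are $O(1)$ terms and $q_{0}=1$, so \eqref{eq:const} suffices. Let $k\geq1$, and write $p=p_{k}$ and $q=q_{k}$. For a probability measure $\nu$, set
\[
I(g,\nu):=\int(|g|^{p}*\nu)^{2/p}(X*\nu)^{1/q}.
\]
By H\"older's inequality, $I(g,\nu)\leq I(g,\nu*\nu')$ for every probability measure $\nu'$.

Let $K$ be a large constant, and let $\Phi$ be a Schwartz function with $\|\Phi\|_{p}=1$ and $\supp\wh{\Phi}\subseteq B(0,K^{-2})$. To a dyadic cube $\tau'$ we associate the probability density $\kappa_{\tau'}:=|\det L_{\tau'}|\,|\Phi\circ L_{\tau'}|^{p}$. Divide $\tau'$ into cubes $\tau''$ that are $K'\leq K$ times smaller, of side length at least $1/N$. For each $z$, the functions $f_{\tau''}\Phi(L_{\tau'}(z-\cdot))$ form a $k$-family whose constant is independent of $K$. Indeed, once $\tau'$ is rescaled to the unit cube, the Fourier supports have grown by at most $K^{-2}$. So \eqref{eq:rescale} yields the pointwise bound
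\[
(|f_{\tau'}|^{p}*\kappa_{\tau'})^{2/p}\leq A(K')^{\eta_{k}+\delta/2}\sum_{\tau''\subseteq\tau'}(|f_{\tau''}|^{p}*\kappa_{\tau'})^{2/p},
\]
with $A\geq1$ independent of $K$. By Minkowski's inequality in $L^{p/2}(\nu)$, the same holds with $\kappa_{\tau'}$ replaced by $\nu*\kappa_{\tau'}$. Hence
\[
I(f_{\tau'},\nu)\leq I(f_{\tau'},\nu*\kappa_{\tau'})\leq A(K')^{\eta_{k}+\delta/2}\sum_{\tau''\subseteq\tau'}I(f_{\tau''},\nu*\kappa_{\tau'}).
\]
Fix $K$ such that $A\leq K^{\delta/2}$. Starting from $\tau$ and the Dirac mass, apply this inequality $m=\lceil\log_{K}(N/r)\rceil$ times, and then convolve once more. This gives
\[
\int|f_{\tau}|^{2}X^{1/q}\lesssim(N/r)^{\eta_{k}+\delta}\sum_{\theta\subseteq\tau}I(f_{\theta},\nu_{\theta}),\qquad\nu_{\theta}:=\kappa_{\tau^{0}}*\cdots*\kappa_{\tau^{m}},
\]
where $\tau=\tau^{0}\supset\cdots\supset\tau^{m}=\theta$ are the successive cubes.

By \eqref{eq:norms}, $|L_{\theta}y|\lesssim2^{i-m}|L_{\tau^{i}}y|$. Minkowski's inequality and a geometric series then show that each moment of $|L_{\theta}y|$ with respect to $\kappa_{\tau^{0}}*\cdots*\kappa_{\tau^{m-1}}$ is bounded uniformly in $m$. Since $\kappa_{\theta}$ decays rapidly, it follows that $\nu_{\theta}\lesssim_{l}w_{\theta}^{(l)}$ for every $l>n+1$.

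Now $G:=|f_{\theta}|^{2}*w_{\theta}^{(2M)}$ is $\theta$-flat, and $|f_{\theta}|^{2}\lesssim G$ by \eqref{eq:const}. So \eqref{eq:pull} gives $(|f_{\theta}|^{p}*\nu_{\theta})^{2/p}\lesssim G$. By Fubini's theorem and \eqref{eq:pull} again,
\[
I(f_{\theta},\nu_{\theta})\lesssim\int G\,(X*w_{\theta})^{1/q}\lesssim\int|f_{\theta}|^{2}(X*w_{\theta})^{1/q}.\qedhere
\]
\end{proof}

\subsection{Lowering the dimension}

We will use the Stein--Weiss interpolation theorem \cite{SW} in the following form. Suppose that a linear operator $T$ satisfies $\int|TF|^{2}W_{i}\leq A_{i}\int|F|^{2}U_{i}$ for finitely many pairs of positive weights $(W_{i},U_{i})$. If $c_{i}\geq0$ and $\sum_{i}c_{i}=1$, then the same inequality holds with $\prod_{i}W_{i}^{c_{i}}$, $\prod_{i}A_{i}^{c_{i}}$ and $\prod_{i}U_{i}^{c_{i}}$.

\begin{proposition}\label{prop:step}
Let $1\leq k\leq n$ be such that $\eta_{k-1}=0$, and write $q=q_{k}$. Let $\delta>0$ and $\gamma,\lambda\in(0,1)$. Let $(f_{\theta})$ be a $k$-family at scale $r^{2}$, with constant $C$ and plane $\Pi$. Let $\tau,\tau_{0}\in\Dy_{r}$ be such that $C\tau_{0}$ meets $\Pi$ and $\dist(C\tau,C\tau_{0})\geq r^{-\gamma}$. Let $X,Y,V$ be bounded positive weights, where $Y$ is $\tau_{0}$-flat and $V$ is $r^{2}$-flat, both of order $M$. Then
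\[
\int|f_{\tau}|^{2}\big(X^{1-\lambda}Y^{\lambda}V^{\lambda/2}\big)^{1/q}\lesssim r^{(1-\lambda)\eta_{k}+\lambda\gamma+\delta}\sum_{\theta\subseteq\tau}\int|f_{\theta}|^{2}Z_{\theta}^{1/q},
\]
where $Z_{\theta}:=(X*w_{\theta})^{1-\lambda}(Y*w_{\theta})^{\lambda}(V*w_{\theta})^{\lambda/2}$.
\end{proposition}

\begin{proof}
Let $\theta$ range over the cubes of $\Dy_{r^{2}}$ in $\tau$ for which $C\theta$ meets $\Pi$. We may assume that there is at least one. We claim that bounded functions $g_{\theta}$ with $\supp\wh{g_{\theta}}\subseteq P_{2C}(\theta)$, and their sum $g$, satisfy
\begin{align}
\int|g|^{2}X^{1/q}&\lesssim r^{\eta_{k}+\delta}\sum_{\theta}\int|g_{\theta}|^{2}(X*w_{\theta})^{1/q},\label{eq:X}\\
\int|g|^{2}Y^{1/(q-1/2)}&\lesssim r^{\gamma+\delta}\sum_{\theta}\int|g_{\theta}|^{2}(Y*w_{\theta})^{1/(q-1/2)},\label{eq:Y}\\
\int|g|^{2}V&\lesssim\sum_{\theta}\int|g_{\theta}|^{2}V.\label{eq:V}
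\end{align}
The first of these is Lemma \ref{lem:weighted}, and the third is Lemma \ref{lem:orth}.

For \eqref{eq:Y}, choose points $b_{0}\in C\tau_{0}\cap\Pi$, $b\in C\tau\cap\Pi$ and $b_{\theta}\in C\theta\cap\Pi$. Set $\omega:=(b-b_{0})/|b-b_{0}|$, and group the cubes into the slabs
\[
S_{l}:=\{\theta\mid l\leq r^{2}\omega\cdot b_{\theta}<l+1\}\qquad(l\in\mathbb{Z}).
\]
The vector $v:=(-2b_{0},1)$ satisfies $|L_{\tau_{0}}v|\lesssim r^{-2}$. If $\theta\in S_{l}$ and $(\xi,\sigma)\in P_{2C}(\theta)$, then $|\xi-b|\lesssim r^{-1}$ and $|\xi-b_{\theta}|\lesssim r^{-2}$, so that
\begin{align*}
(\xi,\sigma)\cdot v&=2(b-b_{0})\cdot\xi-|b|^{2}+|\xi-b|^{2}+O(r^{-4})\\
&=2|b-b_{0}|\,l\,r^{-2}-|b|^{2}+O(r^{-2}).
\end{align*}
Adding an element of $L_{\tau_{0}}^{T}B(0,1)$ to $(\xi,\sigma)$ changes this by $O(r^{-2})$. Since $|b-b_{0}|\geq r^{-\gamma}$, Lemma \ref{lem:orth} applies to the slabs with $A\lesssim r^{\gamma}$:
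\[
\int|g|^{2}Y^{1/(q-1/2)}\lesssim r^{\gamma}\sum_{l}\int\Big|\sum_{\theta\in S_{l}}g_{\theta}\Big|^{2}Y^{1/(q-1/2)}.
\]
Because $\omega$ is parallel to $\Pi$, each $b_{\theta}$ with $\theta\in S_{l}$ lies within distance $r^{-2}$ of the $(k-1)$-plane $\{\xi\in\Pi\mid r^{2}\omega\cdot\xi=l\}$. So $(g_{\theta})_{\theta\in S_{l}}$ is a $(k-1)$-family with constant $2C+2$. As $q_{k-1}=q-\frac12$ and $\eta_{k-1}=0$, Lemma \ref{lem:weighted} now yields \eqref{eq:Y}.

Finally, consider the operator $T(F_{\theta}):=\sum_{\theta}\Psi_{\theta}*F_{\theta}$, acting on bounded compactly supported functions. Apply the three estimates with $g_{\theta}=\Psi_{\theta}*F_{\theta}$. By \eqref{eq:const} and \eqref{eq:pull}, we may replace $g_{\theta}$ by $F_{\theta}$ on their right-hand sides, provided that $V$ becomes $V*w_{\theta}$ there. Interpolate with the parameters
\[
1-\lambda,\qquad\frac{\lambda(q-1/2)}{q},\qquad\frac{\lambda}{2q},
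\]
which add up to $1$. To conclude, let $F_{\theta}$ be the restriction of $f_{\theta}$ to larger and larger balls, and use Fatou's lemma.
\end{proof}

\section{Decoupling}\label{sec:decoupling}

We are now ready to prove the Bourgain--Demeter inequalities at the critical exponent.

\subsection{The paraboloid}

\begin{theorem}\label{thm:dec}
One has $\eta_{k}=0$ for all $0\leq k\leq n$.
\end{theorem}

We already know that $\eta_{0}=0$. For the rest of this subsection, suppose towards a contradiction that $\eta_{k-1}=0<\eta_{k}$ for some $k\geq1$. Write
\[
p=p_{k},\qquad q=q_{k}\geq\tfrac32,\qquad\eta=\eta_{k},\qquad\gamma:=\tfrac12\min(\eta,1).
\]
Let $\delta\in(0,\eta)$. By Definition \ref{def:family}, for some fixed $C$ there are $k$-families at arbitrarily large scales $N$ such that
\begin{equation}\label{eq:extremal}
\sum_{\theta\in\Dy_{N}}\|f_{\theta}\|_{p}^{2}=1\quad\text{and}\quad\|f\|_{p}^{2}\geq N^{\eta-\delta}.
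\end{equation}
For such a family, consider the probability densities $\mu:=|f|^{p}/\|f\|_{p}^{p}$ and $\mu_{r}:=\mu*w_{r}$. For $\alpha\in(0,1)$, set
\[
H(r,\alpha):=\max_{\tau}\int\mu_{r}^{1-\alpha}(\mu_{r}*w_{\tau})^{\alpha},
\]
where the maximum is over the $\tau\in\Dy_{r}$ such that $C\tau$ meets $\Pi$. This quantity measures how well $\mu_{r}$ fills the tubes in the best direction. One has
\begin{equation}\label{eq:Hbounds}
r^{-\alpha}\lesssim H(r,\alpha)\leq1.
\end{equation}
The upper bound is H\"older's inequality. For the lower bound, note that $w_{\tau}\gtrsim r^{-n-2}$ on $B(0,r)$, so that $\mu_{r}*w_{\tau}\gtrsim\mu_{r}/r$.

\begin{proposition}\label{prop:increment}
Let $\alpha>0$ be such that $\lambda:=q\alpha\leq\frac14$, and set $\beta:=\lambda/(2+\lambda)$. Suppose that \eqref{eq:extremal} holds and that $r^{2}\leq N$. Then
\[
H(r,\alpha)\lesssim N^{2\delta}\big(r^{-\gamma\eta}+r^{-\lambda\gamma}H(r^{2},\beta)^{1/q}\big).
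\]
\end{proposition}

\begin{proof}
Let $\tau_{0}$ attain the maximum in $H(r,\alpha)$, and set $\phi:=((\mu_{r}*w_{\tau_{0}})/\mu_{r})^{\lambda}$. This weight is $r$-flat of order $2M\lambda\leq M/2$. By \eqref{eq:pull},
\[
H(r,\alpha)=\int\mu\,(\phi^{1/q}*w_{r})\lesssim\int\mu\,\phi^{1/q}.
\]
Since $|f|^{2}=\|f\|_{p}^{2}\,\mu^{1-1/q}$, it follows from \eqref{eq:extremal} that
\begin{equation}\label{eq:test}
N^{\eta-\delta}H(r,\alpha)\lesssim\int|f|^{2}(\mu\phi)^{1/q}.
\end{equation}

Call $\tau\in\Dy_{r}$ \emph{far} if $\dist(C\tau,C\tau_{0})\geq r^{-\gamma}$, and \emph{near} otherwise. Split $f=f_{\mathrm{near}}+f_{\mathrm{far}}$ accordingly. The near cubes are contained in $O(1)$ dyadic cubes of side length comparable to $r^{-\gamma}$. Moreover, $\int\mu\phi\lesssim\int\mu_{r}\phi\leq1$ by \eqref{eq:smear}. So H\"older's inequality and \eqref{eq:rescale} give
\begin{equation}\label{eq:near}
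\int|f_{\mathrm{near}}|^{2}(\mu\phi)^{1/q}\lesssim\|f_{\mathrm{near}}\|_{p}^{2}\lesssim N^{\eta+\delta}r^{-\gamma\eta}.
\end{equation}

For the far part, we first apply Lemma \ref{lem:weighted} to pass from the unit cube to $\Dy_{r}$:
\begin{equation}\label{eq:far}
\int|f_{\mathrm{far}}|^{2}(\mu\phi)^{1/q}\lesssim r^{\eta+\delta}\sum_{\tau\text{ far}}\int|f_{\tau}|^{2}\big((\mu\phi)*w_{\tau}\big)^{1/q}.
\end{equation}
To bring the weights into the form required by Proposition \ref{prop:step}, factorize
\[
\mu_{r}=UV^{\lambda/2},\qquad\text{where}\quad U:=\mu_{r}\,\mu_{r^{2}}^{-\beta}\quad\text{and}\quad V:=\mu_{r^{2}}^{1-\beta}.
\]
Both $U$ and $V$ are bounded and positive. Moreover, $V$ is $r^{2}$-flat of order $M$, and $V^{\lambda/2}$ is $r^{2}$-flat of order $M/2$. By \eqref{eq:smear}, H\"older's inequality and \eqref{eq:pull},
\[
(\mu\phi)*w_{\tau}\lesssim(\mu_{r}\phi)*w_{\tau}\leq(\mu_{r}*w_{\tau})^{1-\lambda}(\mu_{r}*w_{\tau_{0}}*w_{\tau})^{\lambda}\lesssim X^{1-\lambda}Y^{\lambda}V^{\lambda/2},
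\]
where $X:=U*w_{\tau}^{(M/2)}$ and $Y:=X*w_{\tau_{0}}^{(M/2)}$. Since $Y$ is $\tau_{0}$-flat, Proposition \ref{prop:step} and H\"older's inequality yield
\begin{equation}\label{eq:tau}
\int|f_{\tau}|^{2}\big((\mu\phi)*w_{\tau}\big)^{1/q}\lesssim r^{\eta-\lambda\gamma+\delta}\sum_{\theta\in\Dy_{r^{2}},\,\theta\subseteq\tau}\|f_{\theta}\|_{p}^{2}\Big(\int Z_{\theta}\Big)^{1/q}
\end{equation}
for each far $\tau$. Here we also used that $\eta\geq2\gamma$.

We claim that $\int Z_{\theta}\lesssim H(r^{2},\beta)$ whenever $f_{\theta}\neq0$. Set $u:=1+\lambda/2=1/(1-\beta)$. By \eqref{eq:smear} at radius $r^{2}$, and by \eqref{eq:balls},
\[
U*w_{\theta}\lesssim\big((\mu_{r}*w_{r^{2}})\mu_{r^{2}}^{-\beta}\big)*w_{\theta}\lesssim V*w_{\theta}.
\]
Hence, by Young's inequality, the $L^{u}$ norms of $X*w_{\theta}$ and $Y*w_{\theta}$ are $O(\|V*w_{\theta}\|_{u})$. The three exponents in $Z_{\theta}$ add up to $u$. So H\"older's inequality, followed by Fubini's theorem and \eqref{eq:pull}, gives
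\[
\int Z_{\theta}\lesssim\int(V*w_{\theta})^{u}=\int V\cdot\big((V*w_{\theta})^{\lambda/2}*w_{\theta}\big)\lesssim\int V\,(V*w_{\theta})^{\lambda/2}.
\]
By Jensen's inequality, $(V*w_{\theta})^{\lambda/2}\leq(\mu_{r^{2}}*w_{\theta})^{\beta}$. This proves the claim.

Finally, $\sum_{\theta\in\Dy_{r^{2}}}\|f_{\theta}\|_{p}^{2}\lesssim(N/r^{2})^{\eta+\delta}$ by \eqref{eq:rescale}. Thus \eqref{eq:far} and \eqref{eq:tau} imply that
\[
\int|f_{\mathrm{far}}|^{2}(\mu\phi)^{1/q}\lesssim N^{\eta+\delta}r^{-\lambda\gamma}H(r^{2},\beta)^{1/q}.
\]
Insert this and \eqref{eq:near} into \eqref{eq:test}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Fix an integer $J>4/\gamma$. Define $\lambda_{j}:=q\alpha_{j}$ and $\alpha_{j+1}:=\lambda_{j}/(2+\lambda_{j})$, where $\alpha_{0}>0$ is so small that $\lambda_{j}\leq\gamma^{2}$ for all $j\leq J$. Next, fix $\delta\in(0,\eta)$ such that $2^{J+1}\delta<\alpha_{j}\gamma/2$ for all $j\leq J$. Then take a family as in \eqref{eq:extremal}, with $N$ sufficiently large.

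Let $r_{0}$ be the largest power of $2$ such that $r_{0}^{2^{J}}\leq N$, and set $r_{j+1}:=r_{j}^{2}$. Write
\[
H(r_{j},\alpha_{j})=r_{j}^{-\alpha_{j}h_{j}}\qquad(0\leq j\leq J).
\]
Then $0\leq h_{j}\leq2$, by \eqref{eq:Hbounds}. Since $N<(2r_{0})^{2^{J}}$, the choice of $\delta$ and Proposition \ref{prop:increment} give
\[
H(r_{j},\alpha_{j})\leq\tfrac12r_{j}^{\alpha_{j}\gamma/2}\big(r_{j}^{-\gamma\eta}+r_{j}^{-\lambda_{j}\gamma}H(r_{j+1},\alpha_{j+1})^{1/q}\big)\qquad(0\leq j<J).
\]
As $\gamma\eta\geq2\gamma^{2}\geq3\alpha_{j}$, the first term on the right is at most $\frac12r_{j}^{-2\alpha_{j}}\leq\frac12H(r_{j},\alpha_{j})$. After absorbing it and taking logarithms, we find that
\[
h_{j}\geq\Big(q-\frac12\Big)\gamma+\frac{h_{j+1}}{1+\lambda_{j}/2}\geq\gamma+h_{j+1}-\lambda_{j}\geq h_{j+1}+\frac{\gamma}{2}.
\]
Hence $h_{0}\geq J\gamma/2>2$, which is a contradiction.
\end{proof}

\subsection{The cone}

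For a dyadic cube $\theta$, set
\[
\Gamma_{C}(\theta):=\{\ell(\zeta,1)\mid\zeta\in P_{C}(\theta),\ C^{-1}\leq\ell\leq C\}\subseteq\R^{n+2}.
\]

\begin{corollary}\label{cor:cone}
Let $p=p_{n}$, $C\geq1$ and $\veps>0$. For $\theta\in\Dy_{N}$, let $F_{\theta}\in L^{p}(\R^{n+2})$ have Fourier support in $\Gamma_{C}(\theta)$. Then $\|\sum_{\theta}F_{\theta}\|_{p}^{2}\lesssim N^{\veps}\sum_{\theta}\|F_{\theta}\|_{p}^{2}$.
\end{corollary}

\begin{proof}
Let $K$ be a large constant. A smooth partition of unity in $\ell$ costs a factor $O_{K}(1)$. So we may assume that $|\ell-\ell_{0}|\leq K^{-2}$ on all the Fourier supports, for some $\ell_{0}\in[C^{-1},C]$. Write $F_{\tau}:=\sum_{\theta\subseteq\tau}F_{\theta}$. We claim that, if $\tau$ is divided into cubes $\tau'$ that are $K'\leq K$ times smaller, of side length at least $1/N$, then
\[
\|F_{\tau}\|_{p}^{2}\leq A(K')^{\veps/2}\sum_{\tau'\subseteq\tau}\|F_{\tau'}\|_{p}^{2},
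\]
with $A$ independent of $K$. The corollary follows by iteration, once $K^{\veps/2}\geq A$.

The map $\ell(\zeta,1)\mapsto\ell(\Lambda_{\tau}\zeta,1)$ is linear and preserves $\ell$, so we may suppose that $\tau=[0,1)^{n}$. On the Fourier supports one has $\ell\zeta=\ell_{0}\zeta+O(K^{-2})$. Hence each slice $F_{\tau'}(\cdot,y)$, $y\in\R$, has Fourier support in $\ell_{0}P_{C'}(\tau')$, where $C'$ is independent of $K$. Apply Theorem \ref{thm:dec} to the dilated slices, and then Minkowski's inequality in $L^{p/2}_{y}$.
\end{proof}

\section{Local smoothing in $\Ba^{s}_{p,2,2}(\Rd)$}\label{sec:smoothing}

Theorem \ref{thm:smoothing} is now obtained by cutting the integral in \eqref{eq:repro} into pieces.

\begin{proof}[Proof of Theorem \ref{thm:smoothing}]
Set $s:=\overline{s}(p)+\veps$, and suppose that $\|f\|_{\Ba^{s}_{p,2,2}}=1$. For bounded $j$ one has $\|\psi_{j}(D)f\|_{p}\lesssim1$, by \eqref{eq:repro} and because $\psi_{0}=\psi_{0}\rho$. Lemma \ref{lem:kernel}(a) deals with these terms. So it suffices to prove, for large $R=2^{j}$, that
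\begin{equation}\label{eq:dyadic}
\|e^{it|D|}\psi_{j}(D)f\|_{L^{p}([0,1]\times\Rd)}\lesssim R^{-\veps/2}.
\end{equation}

Choose $N\eqsim R^{1/2}$, and let $\Omega(a):=(2a,1-|a|^{2})/(1+|a|^{2})$ be the inverse stereographic projection from $\R^{n}$ to $\Sd$. Finitely many rotations of $\Omega([0,1)^{n})$ cover the sphere. After a rotation, we therefore only have to estimate the contribution to \eqref{eq:repro} of a measurable set $E\subseteq\Omega([0,1)^{n})$. This contribution is $\sum_{\theta\in\Dy_{N}}h_{\theta}$, where
\[
h_{\theta}:=\int_{E\cap\Omega(\theta)}m_{j}(D)f_{j,\omega}\,d\omega.
\]
Each $\Omega(\theta)$ has measure $O(R^{-n/2})$. So \eqref{eq:repro} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:data}
\sum_{\theta}\|h_{\theta}\|_{p}^{2}\lesssim\int_{\Sd}\|f_{j,\omega}\|_{p}^{2}\,d\omega\leq R^{-2s}.
\end{equation}
Moreover, $h_{\theta}=\chi_{\theta}(D)h_{\theta}$, where $\chi_{\theta}:=\chi_{R,\omega}$ is as in Lemma \ref{lem:kernel}(b), for some $\omega\in\Omega(\theta)$ and a sufficiently large constant $C$.

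Fix a Schwartz function $g$ on $\R$ with $|g|\geq1$ on $[0,1]$ and $\supp\wh{g}\subseteq[-1,1]$. Let $A(p)$ be the norm of the operator
\[
(F_{\theta})_{\theta\in\Dy_{N}}\mapsto\sum_{\theta}g(t)e^{it|D|}\chi_{\theta}(D)F_{\theta}
\]
from $\ell^{2}(L^{p}(\Rd))$ to $L^{p}(\R^{d+1})$. By Lemma \ref{lem:kernel}(b), the term with index $\theta$ has $L^{p}$ norm $O(\|F_{\theta}\|_{p})$. Hence $A(\infty)\lesssim N^{n/2}\eqsim R^{n/4}$, while $A(2)\lesssim1$ by Plancherel's theorem.

The same term has Fourier support in $\{(\xi,\sigma)\mid\xi\in\supp\chi_{\theta},\ |\sigma-|\xi||\leq1\}$. The linear map $(\xi',\xi_{d},\sigma)\mapsto R^{-1}(\xi',\sigma-\xi_{d},\sigma+\xi_{d})$ sends $(|\xi|\Omega(a),|\xi|)$ to
\[
\ell(a,|a|^{2},1),\qquad\ell=\frac{2|\xi|}{R(1+|a|^{2})}.
\]
Since $R^{-1}\eqsim N^{-2}$, it sends this Fourier support into $\Gamma_{C'}(\theta)$ for some constant $C'$. So Corollary \ref{cor:cone} gives $A(p_{n})\lesssim R^{\veps/2}$, where $p_{n}=2(d+1)/(d-1)$.

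By the Riesz--Thorin theorem for mixed norms \cite{BP}, $\log A(p)$ is a convex function of $1/p$. As $\overline{s}(p)=\frac{n}{4}\max(0,1-p_{n}/p)$, it follows that $A(p)\lesssim R^{\overline{s}(p)+\veps/2}$ for all $2<p<\infty$. Combined with \eqref{eq:data}, this yields \eqref{eq:dyadic}.
\end{proof}

\section{Well-posedness for the cubic wave equation}\label{sec:LWP}

In this last section $d=2$. As in \cite{RS}, we write \eqref{eq:NLW} as $u=L(f,g)+N_{3}(u,u,u)$, where
\begin{align*}
L(f,g)(t)&:=\cos(t|D|)f+\frac{\sin(t|D|)}{|D|}g,\\
N_{3}(u_{1},u_{2},u_{3})(t)&:=\pm\int_{0}^{t}\frac{\sin((t-t')|D|)}{|D|}(u_{1}\overline{u_{2}}u_{3})(t')\,dt'.
\end{align*}
Analytic local well-posedness, in the sense of \cite{BT,RS}, means that this equation has a unique solution in $S_{T}$, which is Lipschitz in the data and is given by its absolutely convergent Picard expansion. This is required on any given ball of data if $T$ is small, and for any given $T$ on a small ball of data.

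\begin{proof}[Proof of Theorem \ref{thm:LWP}]
Fix $T_{0}>0$. Since $r>3$, by the contraction principle (see \cite[Theorem 3]{BT}) it suffices to show that, uniformly in $T\leq T_{0}$,
\begin{align}
\|L(f,g)\|_{S_{T}}&\lesssim\|(f,g)\|_{X\times Y},\label{eq:linear}\\
\|N_{3}(u_{1},u_{2},u_{3})\|_{S_{T}}&\lesssim T^{1-3/r}\prod_{i=1}^{3}\|u_{i}\|_{L^{r}([0,T],L^{p})}.\label{eq:trilinear}
\end{align}
Uniqueness in all of $S_{T}$ then follows by applying \eqref{eq:trilinear} on consecutive short intervals.

Lemma \ref{lem:kernel}, applied to $\rho(D)f$ and to each $f_{j,\omega}$, shows that $e^{it|D|}$ is bounded on $\Ba^{\veps}_{p,2,2}$, locally uniformly in $t$. The group is strongly continuous, by Lemma \ref{lem:kernel}(a) and dominated convergence. It is also unitary and strongly continuous on $\dot{H}^{s}$. Next, $\overline{s}(p)=0$ and $r\leq p$. So Theorem \ref{thm:smoothing} and the Strichartz estimates (see \cite{KT})
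\[
\|e^{it|D|}f\|_{L^{8}_{t}L^{4}_{x}}\lesssim\|f\|_{\dot{H}^{3/8}},\qquad\|e^{it|D|}f\|_{L^{6}_{t}L^{6}_{x}}\lesssim\|f\|_{\dot{H}^{1/2}},
\]
together with the group property, show that $e^{\pm it|D|}:X\to S_{T}$ is bounded. This settles \eqref{eq:linear} for $f$ and for the $\dot{H}^{s-1}$ part of $g$. For $g\in\Ba^{\veps-1}_{p,2,2}$, write
\[
\frac{\sin(t|D|)}{|D|}g=\sin(t|D|)\frac{1-\rho(D)}{|D|}g+\int_{0}^{t}\cos(t'|D|)\rho(D)g\,dt'.
\]
Both $(1-\rho(D))|D|^{-1}$ and $\rho(D)$ map $\Ba^{\veps-1}_{p,2,2}$ to $\Ba^{\veps}_{p,2,2}$, by Young's inequality on each dyadic annulus. Hence \eqref{eq:linear} holds.

For \eqref{eq:trilinear}, Sobolev embeddings are enough. The operator $\sin(t|D|)/|D|$ maps $H^{\sigma-1}$ to $H^{\sigma}$ for every $\sigma$, and it is strongly continuous in $t$. For $p=4$ one has $L^{4/3}\subseteq H^{-1/2}$ and $H^{1/2}\subseteq L^{4}\cap\dot{H}^{3/8}$. For $p=6$ one has $L^{2}=H^{0}$ and $H^{1}\subseteq L^{6}\cap\dot{H}^{1/2}$. In both cases
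\[
\|N_{3}(u_{1},u_{2},u_{3})\|_{C([0,T],L^{p}\cap\dot{H}^{s})}\lesssim\|u_{1}\overline{u_{2}}u_{3}\|_{L^{1}([0,T],L^{p/3})},
\]
and H\"older's inequality gives \eqref{eq:trilinear}.
\end{proof}

\end{document}
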